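\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp decay and Painlev\'e IV asymptotics for the defocusing nonlinear Schr\"odinger equation with Coulomb tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on the line with smooth initial data of any size that behave like
$\ell_\pm/x$ as $x\to\pm\infty$. This is the borderline decay at which the data cease to be integrable. We find the rate of
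decay of the solution in the supremum norm for all such data. There are three cases, in which the rate is
$(\log t/t)^{1/2}$, $(\log\log t/t)^{1/2}$ and $t^{-1/2}$. In the first two cases we obtain the exact constant. In the third
case the solution is described, for $x=O(\sqrt t)$, by a specified solution of the Painlev\'e IV equation. For odd data the
three cases are $|\ell_\pm|>1/2$, $|\ell_\pm|=1/2$ and $|\ell_\pm|<1/2$. The proof combines a $\bar\partial$ deformation of
the Riemann--Hilbert problem with a weighted a priori bound for the Jost solutions.
\end{abstract}

\section{Introduction and statement of results}

\subsection{Initial data with Coulomb tails}

Let $q$ be the solution of
\begin{equation}\label{nls}
 iq_t+q_{xx}-2|q|^2q=0,\qquad q(x,0)=q_0(x),\qquad x\in\R.
\end{equation}
We assume that $q_0$ is smooth and that, for some $\ell_\pm\in\C$, some $\delta_0>0$ and all $j\ge0$,
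\begin{equation}\label{data}
 \frac{d^j}{dx^j}\Big(q_0(x)-\frac{\ell_\pm}{x}\Big)=O(|x|^{-1-\delta_0-j})\qquad\text{as }x\to\pm\infty .
\end{equation}
We put $c_\pm=|\ell_\pm|$ and assume $c_++c_->0$. Since $q_0$ lies in every Sobolev space $H^k$, the solution is global and is
continuous in $t$ with values in every $H^k$. Our problem is to find how it decays as $t\to\infty$.

For localized data the answer is classical. The solution decays like $t^{-1/2}$, and
\begin{equation}\label{zm}
 2t|q(x,t)|^2=\nu(x/2t)+o(1),\qquad \nu(z)=-\frac1{2\pi}\log(1-|r(z)|^2),
\end{equation}
where $r$ is the reflection coefficient. This formula is due to Zakharov and Manakov \cite{ZM}. Deift and Zhou \cite{DZ} proved
it when $q_0'$ and $xq_0$ are in $L^2$; see also \cite{DM}. For small data, Hayashi and Naumkin \cite{HN} obtained the rate
$t^{-1/2}$ with the weight $|x|^s$ for any $s>1/2$. These hypotheses imply $q_0\in L^1$, and the data \eqref{data} just miss
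them. Chen \cite{Chen} has recently studied modified scattering for arbitrary $L^2$ data. The mass in the region of interest
here tends to zero, so an approximation in $L^2$ does not describe that region.

For the data \eqref{data}, the Jost solutions are singular at $z=0$ and, as a rule, $|r(z)|\to1$ as $z\to0$. The amplitude in
\eqref{zm} is then infinite at $x=0$. Points of total reflection give rise to the collisionless shock for the KdV equation
\cite{AS,DVZ}. For the focusing Schr\"odinger equation, Kamvissis \cite{Kam} found the amplitude $(\log t/t)^{1/2}$ near a real
spectral singularity. Budylin \cite{Bud} analysed the factorization problem of defocusing type whose diagonal entry vanishes
at the stationary point. Rybkin \cite{Ryb} used this analysis to obtain the amplitude $(\log t/t)^{1/2}$ along one ray, for an
explicit family of KdV data of Wigner--von Neumann type. He recalls Matveev's problem on the large time behavior for such data,
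and he points out that the corresponding question for the Schr\"odinger equation is unsettled. By Galilean invariance,
\eqref{data} covers the tails $\ell_\pm e^{ikx}/x$, which are the Wigner--von Neumann tails of that equation. As far as we
know, the decay rate in the supremum norm has not been determined for the class \eqref{data}, even for small $c_\pm$.

The tails $1/x$ are invariant under the scaling of \eqref{nls}, so one expects self-similar solutions to play a role. These
are governed by Painlev\'e IV \cite{BP,GL}. Their stability as $t\to0$ was studied, for small focusing solutions, by
Guti\'errez and Vega \cite{GV}. We show that the solution is asymptotically self-similar as $t\to\infty$ in exactly one of the
three cases below. In that case an algebraic singularity meets the stationary point, and the parabolic cylinder model problem is
replaced by one for Painlev\'e IV. A model problem of this type was used by Dai and Kuijlaars \cite{DK} for modified Laguerre
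weights. A version with a large parameter was recently analysed in \cite{WWWX} for the mKdV equation with step data.

\subsection{The Painlev\'e IV profile}\label{sec-piv}

Let $\sigma_1,\sigma_3$ be the Pauli matrices and let $\C_+$ be the upper half-plane. For $p\in\C^2$ we write
\[
 p^*=\sigma_1\bar p,\qquad [p]=|p_1|^2-|p_2|^2 .
\]
Given $0<c<1/2$, $-1<\mu<1$ and $\vartheta\in\R$, put
\begin{equation}\label{rpm}
 r_\pm=e^{i\vartheta}(\mu\cos\pi c\pm i\sin\pi c),\qquad \nu_0=-\frac1{2\pi}\log\big((1-\mu^2)\cos^2\pi c\big).
\end{equation}
We state the model Riemann--Hilbert (RH) problem in $\C_+$; the lower half-plane is given by symmetry. For $y\in\R$, we look for
a $2\times2$ matrix $m^\infty(\la;y)$ with columns $u^\infty,w^\infty$ such that
\begin{enumerate}
\item[(a)] $m^\infty/(\la+i)$ belongs to the Hardy space $H^2(\C_+)$, and $\det m^\infty=1$;
\item[(b)] $w^\infty=(u^\infty)^*+r_\pm e^{i(y\la-\la^2)}u^\infty$ for almost every real $\la$ with $\pm\la>0$;
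\item[(c)] $m^\infty(i\beta;y)(-i\beta)^{-i\nu_0\sigma_3}\to I$ as $\beta\to+\infty$.
\end{enumerate}
For the parameters that occur below, we prove that there is a unique solution and that
\begin{equation}\label{Vdef}
 V(y)=\lim_{\beta\to+\infty}\beta\,\frac{m^\infty_{12}(i\beta;y)}{m^\infty_{22}(i\beta;y)}
\end{equation}
is a smooth solution on $\R$ of
\begin{gather}
 V''-\tfrac i2(yV)'+\nu_0V-2|V|^2V=0,\label{ode}\\
 |yV+2iV'|^2-(\nu_0-2|V|^2)^2=c^2.\label{first}
\end{gather}

These equations are a form of Painlev\'e IV. Indeed, let $h=4\im(\bar VV')-y|V|^2$. Then $h'=|V|^2$ by \eqref{ode}, and
$\bar V(yV+2iV')=\frac12(yh'-h)+ih''$. Multiplying \eqref{first} by $|V|^2$ gives
$(h'')^2+\frac14(yh'-h)^2=h'((2h'-\nu_0)^2+c^2)$. Hence $\sigma(s)=-2e^{\pi i/4}h(2e^{\pi i/4}s)$ solves the $\sigma$-form \cite{JM}
\[
 (\sigma'')^2=4(s\sigma'-\sigma)^2-4\sigma'(\sigma'+2i\nu_0+2c)(\sigma'+2i\nu_0-2c).
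\]

\subsection{Statement of results}

We call $q_0$ \emph{resonant} if the system $\phi_1'=q_0\phi_2$, $\phi_2'=\bar q_0\phi_1$ has a nonzero solution that tends to
zero at both ends of the line. This requires $c_+c_->0$. Real data are resonant if and only if $\ell_+\ell_->0$. Define
\[
 \kappa=\begin{cases}c_++c_-&\text{if $q_0$ is not resonant},\\
 c_++c_--\min(2c_+,2c_-,1)&\text{if $q_0$ is resonant}.\end{cases}
\]
Exactly one of the following cases occurs.
\begin{description}
\item[Case I:] $\kappa>0$.
\item[Case II:] $q_0$ is resonant and $c_+=c_-=1/2$.
\item[Case III:] $q_0$ is resonant and $c_+=c_-=c<1/2$.
\end{description}
Let $\Lambda(s)=s^{-\kappa}\log(1/s)$ if $q_0$ is resonant and $\min(c_+,c_-)=1/2$, and let $\Lambda(s)=s^{-\kappa}$ otherwise. Put
\[
 \nu_t=\frac1\pi\log\Lambda(t^{-1/2}),\qquad t\ge9 .
\]

\begin{thm}\label{thm1}
Assume \eqref{data}. As $t\to\infty$,
\[
 \|q(\cdot,t)\|_\infty^2\sim\frac{\kappa\log t}{4\pi t}\quad\text{in Case I},\qquad
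 \|q(\cdot,t)\|_\infty^2\sim\frac{\log\log t}{2\pi t}\quad\text{in Case II}.
\]
In both cases, for every $B>0$,
\begin{equation}\label{mean}
 \frac1{\sqrt{t\nu_t}}\int_{|x|\le B\sqrt{t\nu_t}}\Big|\frac{2t|q(x,t)|^2}{\nu_t}-1\Big|\,dx\to0 .
\end{equation}
\end{thm}

For example, $q_0=c/\sqrt{1+x^2}$ gives $\|q(\cdot,t)\|^2_\infty\sim c\log t/(2\pi t)$ for every $c>0$, however small.

\begin{thm}\label{thm2}
In Case III, the one-sided limits $r(0\pm)$ of the reflection coefficient have the form \eqref{rpm}. The RH problem
{\rm(a)--(c)} has a unique solution for every real $y$, and $V$ satisfies \eqref{ode} and \eqref{first}. Let
\[
 \varphi(t)=\int_{t^{-1/2}}^\infty\frac{\nu(z)}z\,dz=\Big(\frac{\nu_0}2+o(1)\Big)\log t .
\]
Then $\|q(\cdot,t)\|_\infty$ is of exact order $t^{-1/2}$, and, uniformly for $x/\sqrt t$ in compact sets,
\begin{equation}\label{selfsim}
 q(x,t)=\frac{e^{-2i\varphi(t)}}{\sqrt t}\,V\Big(\frac x{\sqrt t}\Big)+o(t^{-1/2})\qquad\text{as }t\to\infty.
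\end{equation}
\end{thm}

For odd data the free Schr\"odinger flow decays like $t^{-1/2}$ whatever the size of the tail. The nonlinear flow has a transition.

\begin{cor}\label{cor}
Let $q_0$ be odd and $c=c_\pm$. If $c>1/2$, we are in Case I with $\kappa=2c-1$. If $c=1/2$, we are in Case II. If $c<1/2$, then
\eqref{selfsim} holds with $\nu_0=-\pi^{-1}\log\cos\pi c$. In that case $V$ is, up to a constant phase, the solution of
\eqref{ode} with
\[
 V(0)=0,\qquad V'(0)=\tfrac12\sqrt{c^2+\nu_0^2}.
\]
\end{cor}

The convergence in \eqref{mean} cannot be made uniform in general, since odd solutions vanish at $x=0$. We do not determine the
phase of $q$ in Cases I and II.

\subsubsection*{Outline of the rest of the paper}

Section \ref{sec-scat} describes the scattering data near $z=0$. In Section \ref{sec-weight} we bound the Jost solutions in terms
of a $g$-function in the sense of \cite{DVZ}. The bound comes from a reproducing kernel argument, related to the Hilbert space
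approach to inverse scattering in \cite{VY}, and it takes the place of all local parametrices. In Section \ref{sec-upper} we use
the $\bar\partial$ method of \cite{MM,DM} to remove the reflection outside two intervals. This reduces the upper bound to a
Schwarz lemma, as for reflectionless Dirac operators \cite{Rem}. The theorems are proved in Sections \ref{sec-thm1} and
\ref{sec-thm2}, and the corollary in Section \ref{sec-odd}.

\section{The scattering data}\label{sec-scat}

\subsection{Jost solutions}

Equation \eqref{nls} is the compatibility condition of $\psi_x=L\psi$ and $\psi_t=H\psi$, where
\begin{equation}\label{lax}
 L=\frac{iz}2\sigma_3+Q,\quad H=-\frac{iz^2}2\sigma_3-zQ+i\sigma_3Q_x-i|q|^2\sigma_3,\quad
 Q=\begin{pmatrix}0&q\\\bar q&0\end{pmatrix}.
\end{equation}
If $\psi$ is a solution at $z$, then $\psi^*$ is a solution at $\bar z$.

We note that $q(\cdot,t)-q_0\in L^1$ for every $t$. Indeed, $d=q-q_0$ satisfies $id_t+d_{xx}-2|q|^2d=2|q|^2q_0-q_0''$, and $x$
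times the right side is bounded in $L^2$ on bounded time intervals. An energy estimate with the weights
$\min(\sqrt{1+x^2},n)$, $n\to\infty$, gives $xd\in L^2$.

\begin{lem}\label{lem-jost}
Let $s>0$, $|z|=1$ and $\im z\ge0$. On $[0,\infty)$, let $Q_1$ be the matrix of the potential $\ell/(y+s)$, and let $P$ be any
integrable $2\times2$ matrix function. Then $\psi'=(\frac{iz}2\sigma_3+Q_1+P)\psi$ has a unique solution $e^{izy/2}u$ with
$u(y)\to e_1$ as $y\to\infty$. It is analytic in $P\in L^1$, and
\[
 |u(y)|\le C\big(1+(y+s)^{-|\ell|}\big),
\]
where $C$ depends only on $|\ell|$ and on a bound for $\|P\|_1$.
\end{lem}

\begin{proof}
We have $u'=(D+Q_1+P)u$ with $D=\diag(0,-iz)$. For $y\ge y_0=2|\ell|+1$ put $u=(I+N)\hat u$, where $N=(i/z)\sigma_3Q_1$.
Then $\|N\|\le1/2$ and $[D,N]=-Q_1$, so that
\[
 \hat u(y)=e_1-\int_y^\infty\diag(1,e^{iz(y'-y)})\hat P(y')\hat u(y')\,dy',
\]
where $\hat P=(I+N)^{-1}(P+(Q_1+P)N-N')$ is integrable. Iteration gives the assertions for $y\ge y_0$. For $y<y_0$ we use
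$\re(-iz)\ge0$ and Gronwall's inequality, which give $|u(y)|\le|u(y_0)|\exp\int_y^{y_0}\|Q_1+P\|$.
\end{proof}

With $s=|z|$, the substitution $y=sx$ replaces $z$ by $z/s$ and $q$ by $q_s(y)=s^{-1}q(y/s)$. The norm of $q_s-\ell_+/(y+s)$ in
$L^1(0,\infty)$ does not depend on $s$. So for every $t$ and every $z\neq0$ with $\im z\ge0$ we have Jost solutions
$e^{izx/2}u$ and $e^{-izx/2}v$, where $u\to e_1$ as $x\to+\infty$ and $v\to e_2$ as $x\to-\infty$. For fixed $(x,t)$,
\begin{equation}\label{zero}
 u=O(|z|^{-c_+}),\qquad v=O(|z|^{-c_-})\qquad\text{as }z\to0 .
\end{equation}
The Volterra equation also shows, as for integrable potentials, that $u,v$ are analytic in $\C_+$, are continuous up to
$\R\setminus\{0\}$, and tend to $e_1,e_2$ as $z\to\infty$.

The class \eqref{data} is invariant under $q(x)\mapsto q(-x)$. The function $u$ of the new potential is
$(\bar v_2,-\bar v_1)^T$ evaluated at $(-x,-\bar z)$. Thus every statement about $u$ has a counterpart for $v$, and we say that the
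latter follows \emph{by reflection}. We put
\[
 f=u_2/u_1,\qquad g=v_1/v_2,\qquad a=\det(u,v).
\]

\begin{lem}\label{lem-ineq}
Let $\beta=\im z>0$ and $M=\|q(\cdot,t)\|_\infty$. Then
\begin{gather}
 1\le[u]\le|u|^2\le(1+2M/\beta)[u],\label{u-bracket}\\
 \log|u(x_1)|^2-\log|u(x_2)|^2\le\frac2\beta\int_{x_1}^{x_2}|q|^2dx,\qquad x_1<x_2,\label{growth}
\end{gather}
and the counterparts for $v$ hold. Moreover $|a|\ge1$, $|f|,|g|\le\min(1,2M/\beta)$, $|g_x|\le|z|+2M$, and
$\beta g(i\beta)\to q(x,t)$ as $\beta\to\infty$.
\end{lem}

\begin{proof}
For $\psi=e^{izx/2}u$ we have $[\psi]'=-\beta|\psi|^2$ and $(|\psi|^2)'\ge-(\beta+2M)|\psi|^2$. Therefore
$[\psi]=\beta\int_x^\infty|\psi|^2\ge\beta|\psi|^2/(\beta+2M)$. Also $[u]'=\beta([u]-|u|^2)\le0$. This proves \eqref{u-bracket}.

The Hermitian part of $L$ has eigenvalues $\pm\sqrt{\beta^2/4+|q|^2}$. Since $\sqrt{\beta^2+4|q|^2}-\beta\le2|q|^2/\beta$, we
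get \eqref{growth}. The identity $|a|^2=|u_1\bar v_1-u_2\bar v_2|^2-[u][v]$ gives $|a|\ge1$. The remaining assertions follow from
$|g|\le1$ and the Riccati equation $g'=izg+q-\bar qg^2$, which gives $g=\int_{-\infty}^xe^{iz(x-x')}(q-\bar qg^2)\,dx'$.
\end{proof}

Let $\theta=xz-tz^2$. Now $q$ and $q_x$ tend to zero as $|x|\to\infty$, locally uniformly in $t$. Hence, for real $z\ne0$ and a
solution $\psi$ of both equations \eqref{lax}, the limits of $e^{-izx\sigma_3/2}\psi$ as $x\to\pm\infty$ evolve by
$e^{-iz^2t\sigma_3/2}$. It follows that $e^{i\theta/2}u$ and $e^{-i\theta/2}v$ solve both equations, for real $z$ and by analytic
continuation for $z\in\C_+$. In particular $a$ depends only on $z$. For real $z\ne0$ we have $[u]=-[v]=1$ and
\begin{equation}\label{scat}
 w:=v/a=u^*+re^{i\theta}u,\qquad u/a=v^*+\tilde re^{-i\theta}v,
\end{equation}
where $r=r(z)$, $\tilde r=-\bar r\bar a/a$ and $1-|r|^2=|a|^{-2}$. Under reflection, $r(z)$ becomes $-\overline{\tilde r(-z)}$.
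At $x=t=0$,
\begin{equation}\label{glue}
 a=u_1v_2(1-fg),\qquad r=\frac{\bar u_1}{u_1}\,\frac{g-\bar f}{1-fg}.
\end{equation}

\subsection{Behavior at zero energy}

For real $z$ put
\[
 n_c(z)=\begin{cases}(-iz)^{2c},&0<c<1/2,\\-iz\log(1/|z|),&c=1/2,\\-iz,&c>1/2.\end{cases}
\]

\begin{lem}\label{lem-low}
Let $x=t=0$, $z\in\R\setminus\{0\}$ and $c=c_+$. Then $(z\partial_z)^ju=O(1+|z|^{-c})$ for every $j$. If $c=0$, then $u$ has a limit
as $z\to0$, and $f$ tends to some $f_0$ with $|f_0|<1$. If $c>0$, there are $k\ne0$, $D_+>0$ and $|f_0|=1$ such that, as $z\to0$,
\[
 u_1\sim k(-iz)^{-c},\qquad 1-f/f_0\sim D_+n_c(z),\qquad (z\partial_z)^j(f-f_0)=O(|n_c(z)|).
\]
The solution at $z=0$ with initial value $(1,f_0)^T$ then tends to zero at $+\infty$. The same statements hold for $v$, $v_2$, $g$,
with constants $c_-$, $g_0$, $D_-$ and the initial value $(g_0,1)^T$.
\end{lem}

\begin{proof}
Let $s=|z|$, $q=q_0$ and $\psi=e^{izx/2}u$. By \eqref{data}, the functions $(s\partial_s)^jq_s$ with $j\ge1$ have a finite norm in
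$L^1(0,\infty)$ that does not depend on $s$. Lemma \ref{lem-jost} and Cauchy's estimates in $P$ show that all derivatives
$(s\partial_s)^ju$, at fixed $y=sx$, are $O(1+(y+s)^{-c})$. This proves the first assertion. The operator $s\partial_s$ at fixed $x$
equals $s\partial_s+y\partial_y$, and $y\partial_y\psi=xL\psi$. Hence we also have
\begin{equation}\label{symb}
 (z\partial_z)^j\psi(x,z)=O\big((s(1+x))^{-c}\big),\qquad 0\le x\le1/s,\quad s\le1 .
\end{equation}
If $c=0$, the potential is integrable on the half-line, and $u$ is continuous at $z=0$ with $[u]=1$.

Let $c>0$. After multiplying $q$ by a constant phase we may assume $\ell_+=c$. Put $e_\pm=(1,\pm1)^T$. By Levinson's theorem
\cite[Chapter 3]{CL}, there are solutions at $z=0$ with
\[
 \phi=x^{-c}(e_-+o(1)),\qquad \hat\phi=x^c(e_++o(1))\qquad\text{as }x\to\infty.
\]
We have $\det(\phi,\hat\phi)=2$. By uniqueness of the decaying solution, $\phi^*=-\phi$. Write $\psi=X\phi+Y\hat\phi$. Then
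\begin{equation}\label{XY}
 X'=\tfrac{iz}4\det(\sigma_3\psi,\hat\phi),\qquad Y'=\tfrac{iz}4\det(\phi,\sigma_3\psi),\qquad \det(\phi,\sigma_3\phi)=|\phi|^2 .
\end{equation}
On $[0,1/s]$ we have $|X'|\le Cs^{1-c}$ and $|Y'|\le Cs^{1-c}(1+x)^{-2c}$, while $Y(1/s)=O(s^c)$. Since $|n_c|$ is comparable to
$s\int_0^{1/s}(1+x)^{-2c}dx$, we find $|Y|\le Cs^{-c}|n_c|$ on this interval. Next apply $(z\partial_z)^j$ to
$Y(0)=Y(1/s)-\int_0^{1/s}Y'dx$. Using \eqref{symb} and $(x\partial_x)^j\phi=O(x^{-c})$, we get
\begin{equation}\label{Ysymb}
 (z\partial_z)^jY(0)=O(s^{-c}|n_c|).
\end{equation}

The Jost solution of the potential $c/x$ is
\[
 \sqrt{\zeta/2\pi}\,\big(K_{c+1/2}(\zeta)e_-+K_{c-1/2}(\zeta)e_+\big),\qquad \zeta=-izx/2,
\]
where $K$ denotes the modified Bessel function. Fix $0<\eta<1$. As $s\to0$, $q_s-c/y$ tends to zero in $L^1(\eta,\infty)$. So for
$z=\pm s$ and $\zeta=\mp i\eta/2$,
\begin{align*}
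 X(\eta/s)&=(\eta/s)^{c}\big(\sqrt{\zeta/2\pi}\,K_{c+1/2}(\zeta)+o(1)\big),\\
 Y(\eta/s)&=(\eta/s)^{-c}\big(\sqrt{\zeta/2\pi}\,K_{c-1/2}(\zeta)+o(1)\big).
\end{align*}
We have $X(x)=X(0)+O(\eta s^{-c})$ for $x\le\eta/s$. Letting $s\to0$ and then $\eta\to0$, we obtain $X(0)\sim k_1(-iz)^{-c}$ with
$k_1>0$. If $c<1/2$, then $Y(0)=Y(\eta/s)+O(\eta^{1-2c}s^c)$, and in the same way $Y(0)\sim k_2(-iz)^c$ with $k_2>0$.
If $c\ge1/2$, we insert $\psi=X\phi+Y\hat\phi$ in the equation for $Y'$ and find
\[
 Y(0)=Y(\eta/s)-\frac{iz}4X(0)\int_0^{\eta/s}|\phi|^2dx+O(\eta s^{-c}|n_c|).
\]
Here $Y(\eta/s)=o(s^{-c}|n_c|)$ for fixed $\eta$. So in all cases $Y(0)/X(0)$ is asymptotic to a positive multiple of $n_c$.

Finally, put $f_0=\phi_2(0)/\phi_1(0)$. Then $u_1\sim X(0)\phi_1(0)$ and
\[
 1-\frac f{f_0}=-\frac{2Y(0)}{\phi_2(0)u_1}\sim\frac{2Y(0)}{|\phi_1(0)|^2X(0)}.
\]
Together with \eqref{Ysymb} this proves the lemma for $u$. The rest follows by reflection, since $\overline{n_c(-z)}=n_c(z)$.
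\end{proof}

\begin{prop}\label{prop-r}
\begin{enumerate}
\item[\rm(a)] For real $z$, $|a(z)|$ is comparable to $\Lambda(|z|)$ when $0<|z|\le1/2$, and it is bounded when $|z|\ge1/2$.
\item[\rm(b)] We have $|r^{(j)}(z)|\le C_j|z|^{-j}$ for all $j$, and $r(z)\to0$ as $z\to\pm\infty$. The limits $r(0\pm)$ exist and
have the same nonzero modulus.
\item[\rm(c)] In Case III these limits have the form \eqref{rpm}, with $\mu=(D_+-D_-)/(D_++D_-)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use \eqref{glue} and Lemma \ref{lem-low}. Only the behavior as $z\to0$ needs comment. Resonance means $f_0g_0=1$. If it does not
occur, then $1-fg$ has a nonzero limit, which gives the bounds and the existence of $r(0\pm)$. If it occurs, then
\[
 1-fg\sim D_+n_{c_+}+D_-n_{c_-},\qquad
 g-\bar f=g_0\big(D_+\bar n_{c_+}-D_-n_{c_-}\big)+o(|n_{c_+}|+|n_{c_-}|).
\]
On each side of $0$, the functions $n_{c_\pm}$ have constant arguments and lie in the same closed quadrant. So $|1-fg|$ is comparable
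to $|n_{c_+}|+|n_{c_-}|$, and this quantity also bounds all derivatives $(z\partial_z)^j$ of $1-fg$ and $g-\bar f$. The bounds and the
existence of $r(0\pm)$ follow again. In Cases I and II, $|a|\to\infty$ and so $|r(0\pm)|=1$. In Case III we have
$n_c=|z|^{2c}e^{\mp i\pi c}$ and $\bar u_1/u_1\to(\bar k/k)e^{\mp i\pi c}$ as $z\to0\pm$. This gives (c), with
$e^{i\vartheta}=g_0\bar k/k$.
\end{proof}

\section{A weighted bound for the Jost solutions}\label{sec-weight}

\subsection{Scaling and the $g$-function}

Fix $t\ge9$. From now on we use the variables
\[
 y=x/\sqrt t,\qquad \la=z\sqrt t=\alpha+i\beta,\qquad \xi=y/2,\qquad \theta=y\la-\la^2 .
\]
Then $u,v$ are the Jost functions of $V_t(y)=\sqrt t\,q(y\sqrt t,t)$, and Lemma \ref{lem-ineq} holds with $M=M_t=\|V_t\|_\infty$.
The functions $a,r,\tilde r$ are evaluated at $\la/\sqrt t$, and we write $R=re^{i\theta}$. The bounds $|r^{(j)}|\le C_j|\la|^{-j}$ hold
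uniformly in $t$.

Fix $0<\ep<1/10$. We call $A$ \emph{admissible} if
\[
 A\ge A_0,\qquad A^2\ge2\nu_t,\qquad A\ge M_t,
\]
where $A_0\ge1/\ep$ is a large constant. In this section and the next, $A$ is admissible. All constants, including $A_0$, depend
only on $q_0$ and $\ep$. They do not depend on $t$, $y$ or $A$.

Put $\zeta=\la-\xi+\ep A$ and define $W=W_0W_1$ in $\C_+$ by
\[
 W_0=\exp\Big(-2i\int_{-A}^\zeta\big(s-\sqrt{s^2-A^2}\big)\,ds\Big),\qquad W_1=\Big(\frac\la{\la+i}\Big)^\gamma .
\]
The square root behaves like $s$ at infinity. We fix a real $\gamma\ge2(c_++c_-)+2$ such that $r|W_1|/W_1$ is continuous at $\la=0$.
This is possible by Proposition \ref{prop-r}(b), since $|W_1|/W_1\to e^{\pm i\pi\gamma/2}$ as $\la\to0\pm$.

The harmonic function $\log|W_0|$ is bounded. If $\varsigma$ is the semicircle probability measure on $[-1,1]$, its boundary values are
\begin{equation}\label{W0}
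 \log|W_0(\alpha)|=-\pi A^2\,\varsigma\{s:\ \alpha>\xi-\ep A+As\}.
\end{equation}
So $|W|\le1$, and $|W_0|=e^{-\pi A^2}$ for real $\zeta\ge A$. Proposition \ref{prop-r}(a) gives
$|a|\le Ce^{\pi\nu_t}\max(1,|\la|^{-\kappa-1})$ on $\R$. Hence, for some $c_0>0$,
\begin{equation}\label{right}
 1-|R|^2\ge c_0|W|\qquad\text{for real }\zeta\ge A .
\end{equation}
We also have
\begin{equation}\label{logder}
 \frac d{d\la}\log\frac{e^{i\theta}}{W_0}=2i\big(\ep A-\sqrt{\zeta^2-A^2}\big).
\end{equation}
If $\re\zeta\le-A$, then $-\re\sqrt{\zeta^2-A^2}\ge\sqrt{(\re\zeta)^2-A^2}\ge|\re\zeta|-A$. Integrating \eqref{logder} vertically from the
real line, we get
\begin{equation}\label{decay}
 |e^{i\theta}/W_0|\le e^{-\ep\beta|\alpha-\xi|}\qquad\text{for }\alpha\le\xi-(1+\ep)A .
\end{equation}

\subsection{An analytic approximation of $R$}

\begin{lem}\label{lem-trial}
There are a constant $\eta>0$ and a function $h\in H^\infty(\C_+)$ such that
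\[
 1-|R-\eta Wh|^2\ge\eta|W|\qquad\text{almost everywhere on }\R .
\]
\end{lem}

\begin{proof}
Let $\chi_0$ be the continuous piecewise linear function that equals $1$ for $\zeta\le A$ and $0$ for $\zeta\ge A+1$. On $\R$ write
\[
 h_0=\chi_0R|W|/W=be^{i\Phi},\qquad b=\chi_0r|W_1|/W_1,\qquad \Phi=\theta-\arg W_0 .
\]
We have $|b|\le1$, and $b$ has a modulus of continuity that is independent of $t,y,A$. By \eqref{logder},
$\Phi'=2\ep A-2\re\sqrt{\zeta^2-A^2}$. Thus $\Phi'\ge N:=\ep A$ on the support of $b$ if $A_0$ is large, and
\[
 |\Phi'(\la)-\Phi'(s)|\le C\big(|\la-s|+\sqrt{A|\la-s|}\big),\qquad \la,s\in\R .
\]
Take a Schwartz function $k$ with integral $1$ and Fourier transform supported in $[-1,1]$, and put
\[
 h(\la)=\int_\R b(s)\,e^{i\Phi(s)+i\Phi'(s)(\la-s)}\,Nk(N(\la-s))\,ds .
\]
This function is bounded. For each $s$ the integrand has spectrum in $[0,\infty)$, so $h\in H^\infty(\C_+)$. Moreover
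\[
 |h(\la)-h_0(\la)|\le\int_\R|b(\la-s/N)-b(\la)|\,|k(s)|\,ds+C\big(N^{-2}+A^{1/2}N^{-3/2}\big)\le\tfrac14
\]
if $A_0$ is large. Since $\bar RWh_0=\chi_0|R|^2|W|$ and $|h|\le2$, it follows that
\[
 1-|R-\eta Wh|^2\ge1-|R|^2+\eta|W|\big(2\chi_0|R|^2-\tfrac12-4\eta\big).
\]
Take $\eta=\min(1/8,c_0/2)$. Where $\chi_0=1$, we use $1-|R|^2\ge2\eta|W|(1-|R|^2)$. Elsewhere we use \eqref{right}. In both
cases the right side is at least $\eta|W|$.
\end{proof}

\subsection{The a priori bound}

\begin{prop}\label{prop-apriori}
For all $\la\in\C_+$,
\begin{equation}\label{apriori}
 |u(\la)|^2\le\frac{C(1+A/\beta)}{|W(\la)|}.
\end{equation}
The same bound holds for $v$, with the weight obtained from $W$ by reflection.
\end{prop}

\begin{proof}
Consider the matrix
\[
 \mathcal G=u(\sigma_1w)^T+w(\sigma_1u)^T=(I+S)(I-S)^{-1},\qquad S=\begin{pmatrix}0&g\\f&0\end{pmatrix}.
\]
Since $\|S\|\le1$, its Hermitian part is nonnegative in $\C_+$. By \eqref{scat}, on $\R\setminus\{0\}$ the Hermitian part equals
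\[
 uu^\dagger+u^*(u^*)^\dagger+Ru(u^*)^\dagger+\bar Ru^*u^\dagger,
\]
where $\dagger$ is the conjugate transpose. Fix $\la_0\in\C_+$ with imaginary part $\beta_0$, and let $p=u(\la_0)$. For real $\la$ put
\[
 F=\frac{p^\dagger\sigma_3u}{\la-\bar\la_0},\qquad G=\frac{p^\dagger\sigma_3u^*}{\la-\bar\la_0},\qquad\text{so that}\quad
 \bar G=\frac{p_1u_2-p_2u_1}{\la-\la_0}.
\]
Both $F$ and $\bar G$ extend analytically to $\C_+$. The harmonic function $\re(p^\dagger\sigma_3\mathcal G\sigma_3p)$ is nonnegative. It
equals $[p]$ at $\la_0$, because $\det(u,w)=1$. Such a function dominates the Poisson integral of its boundary values, so
\begin{equation}\label{bessel}
 \int_\R\big(|F|^2+|G|^2+2\re(RF\bar G)\big)\,d\la\le\frac{\pi[p]}{\beta_0}.
\end{equation}
The integrand is at least
\[
 (1-|R-\eta Wh|^2)|F|^2+2\eta\re(WhF\bar G).
\]
By \eqref{zero} and the choice of $\gamma$, the analytic functions $WhF\bar G$ and $WF^2$ are $O((1+|\la|)^{-2})$ throughout $\C_+$.
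The first therefore has integral zero, and Lemma \ref{lem-trial} gives
\[
 \int_\R|W||F|^2d\la\le C[p]/\beta_0 .
\]
The Poisson formula for $WF^2$ now yields $|W(\la_0)||F(\la_0)|^2\le C[p]/\beta_0^2$. But $F(\la_0)=[p]/(2i\beta_0)$. Hence
$|W(\la_0)|[p]\le C$, and \eqref{apriori} follows from \eqref{u-bracket}.
\end{proof}

\section{The upper bound}\label{sec-upper}

\subsection{First transformation: opening of the lenses}

Let $0\le\chi\le1$ be a smooth function on $\R$ such that
\begin{align*}
 \chi(\alpha)&=0\quad\text{if }\alpha\ge\xi-(1+\ep)A\ \text{ or }\ |\alpha|\le\ep A,\\
 \chi(\alpha)&=1\quad\text{if }\alpha\le\xi-(1+2\ep)A\ \text{ and }\ |\alpha|\ge2\ep A .
\end{align*}
Let $\tilde\chi$ be the corresponding function on the right of $\xi$. We take the first four derivatives of both to be bounded by a
constant. Outside the set
\[
 K=[\xi-(1+2\ep)A,\ \xi+(1+2\ep)A]\cup[-2\ep A,\ 2\ep A]
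\]
one of $\chi,\tilde\chi$ equals $1$. The length of $K$ is at most $(2+8\ep)A$.

Fix a smooth function $\tau(\beta)$ that equals $1$ near $0$ and vanishes for $\beta\ge1$. Put
\[
 \rho(\alpha+i\beta)=\tau(\beta)\sum_{j=0}^3\frac{(i\beta)^j}{j!}(\chi r)^{(j)}(\alpha),
\]
and define $\tilde\rho$ in the same way from $\tilde\chi\tilde r$. By Proposition \ref{prop-r}(b), these functions are bounded and tend to
zero at infinity, and their $\bar\partial$ derivatives are $O(\beta^3)$. With $m=(u,w)$ let
\[
 m^{(1)}=m\begin{pmatrix}1&-\rho e^{i\theta}\\-a^2\tilde\rho e^{-i\theta}&1\end{pmatrix}.
\]
The supports of $\rho$ and $\tilde\rho$ are disjoint, and $\det m=1$. Therefore $\bar\partial m^{(1)}=\omega m^{(1)}$, where
\[
 \omega=-(\bar\partial\rho)\,e^{i\theta}\,u\,(-u_2,u_1)-(\bar\partial\tilde\rho)\,e^{-i\theta}\,v\,(v_2,-v_1).
\]
This matrix is traceless and is supported in $\beta\le1$, $|\alpha-\xi|\ge A$, $|\alpha|\ge1$. There $|W_1|\ge2^{-\gamma}$. So
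\eqref{decay}, \eqref{apriori} and their reflections give $\|\omega\|\le CA\beta^2e^{-\ep\beta|\alpha-\xi|}$, and hence
\begin{equation}\label{omega}
 \|\omega\|_{L^1}+\|\omega\|_{L^\infty}\le C/A .
\end{equation}

\subsection{Second transformation: removal of the $\bar\partial$ derivative}

Extend $\omega$ to the lower half-plane by $\omega(\bar\la)=\sigma_1\overline{\omega(\la)}\sigma_1$. By \eqref{omega}, for large $A_0$ the equation
\[
 E(\la)=I-\frac1\pi\iint_\C\frac{E(s)\omega(s)}{\la-s}\,d^2s
\]
has a unique bounded solution. It is continuous, tends to $I$ at infinity, and satisfies $\bar\partial E=-E\omega$. Moreover
\begin{equation}\label{E}
 \|E-I\|_\infty\le C/A,\qquad \|E(i\beta)-I\|\le C/(A\beta)\quad\text{for }\beta\ge2 .
\end{equation}
Liouville's theorem gives $\det E=1$, and uniqueness gives $E(\bar\la)=\sigma_1\overline{E(\la)}\sigma_1$. For real $\la$, the matrix $E$
therefore commutes with the operation $*$ and preserves $[\,\cdot\,]$.

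The matrix $(\tilde u,\tilde w)=Em^{(1)}$ is analytic in $\C_+$, continuous up to $\R\setminus\{0\}$, and tends to $I$ at infinity. Put
$\tilde v=a\tilde w$. From \eqref{scat} we obtain, on $\R\setminus\{0\}$,
\begin{equation}\label{newscat}
\begin{aligned}
 &[\tilde u]=1,&&\tilde w=\tilde u^*+(1-\chi)R\tilde u&&\text{for }\la\le\xi,\\
 &[\tilde v]=-1,&&\tilde u/a=\tilde v^*+(1-\tilde\chi)\tilde re^{-i\theta}\tilde v&&\text{for }\la\ge\xi .
\end{aligned}
\end{equation}

\begin{lem}\label{lem-schur}
The function $\tilde g=\tilde w_1/\tilde w_2$ extends from $\C_+$ to an analytic function on $\C\setminus K$, with $|\tilde g|\le1$ and
$\tilde g(\infty)=0$. For $\beta\ge2$ we have $|\tilde g(i\beta)-g(i\beta)|\le C/(A\beta)$.
\end{lem}

\begin{proof}
By \eqref{newscat}, $[\tilde u]>0>[\tilde w]$ on $\R\setminus\{0\}$. In particular $\tilde u_1$ has no real zeros. It tends to $1$ at
infinity. For $|\la|<\ep A$ we have $\tilde u=Eu$. Since $|u_2|\le|u_1|$ and $E$ is close to $I$, it follows that $\tilde u_1\ne0$ and that
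$\tilde f=\tilde u_2/\tilde u_1$ is bounded there.

All of this remains true, uniformly in $s\in[0,1]$, when $\rho,\tilde\rho$ are replaced by $s\rho,s\tilde\rho$. The matrix $E$ depends
continuously on $s$. By the argument principle, the number of zeros of $\tilde u_1$ in $\C_+$ does not depend on $s$, and it is zero for
$s=0$. Thus $\tilde f$ is bounded and analytic in $\C_+$, and $|\tilde f|\le1$ by the maximum principle. In the same way $|\tilde g|\le1$.

On $\R\setminus K$, \eqref{newscat} shows that $\tilde w$ is a multiple of $\tilde u^*$, so $\tilde g=\bar{\tilde f}$. Hence
$\overline{\tilde f(\bar\la)}$ continues $\tilde g$ to the lower half-plane. For $\beta\ge2$ we have $\tilde w=Ew$, and the last assertion
follows from \eqref{E}.
\end{proof}

\subsection{The bound for $M_t$}

We use a theorem of Pommerenke \cite{Pom}. If $K\subset\R$ is compact and $\tilde g$ is analytic on $\C\setminus K$, with $|\tilde g|\le1$ and
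$\tilde g(\infty)=0$, then $|\lim_{\la\to\infty}\la\tilde g(\la)|$ is at most one quarter of the length of $K$.

\begin{prop}\label{prop-upper}
For all $t\ge9$ we have $M_t\le\frac12(1+5\ep)\max(A_0,\sqrt{2\nu_t})$.
\end{prop}

\begin{proof}
Let $A$ be admissible. Since $\beta g(i\beta)\to V_t(y)$, Lemma \ref{lem-schur} and Pommerenke's theorem give
$|V_t(y)|\le\frac12(1+4\ep)A+C/A$ for every $y$. For large $A_0$ this implies
\[
 M_t\le\tfrac12(1+5\ep)A .
\]
Now choose $A=\max(A_0,\sqrt{2\nu_t},2M_t/(1+6\ep))$, which is finite and admissible. The last inequality shows that the maximum is
not attained by the third entry.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec-thm1}

In Cases I and II we have $\nu_t\to\infty$. Put $A=\sqrt{2\nu_t}$. Since $\ep$ is arbitrary, Proposition \ref{prop-upper} gives
\begin{equation}\label{upper}
 M_t^2\le(1+o(1))A^2/4 .
\end{equation}
In particular $A$ is admissible for large $t$.

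Fix $B>2\ep$ and $T>1$. Let $\la=iTA$, $y_1=-BA$ and $y_2=BA$. The function $\log|a|$ is nonnegative and harmonic in $\C_+$. By Proposition
\ref{prop-r}(a), its boundary values are at least $(1-o(1))\pi\nu_t$ on $[-A^2,A^2]$. The harmonic measure of this interval at $\la$ tends
to $1$. Thus
\[
 \log|a(\la)|^2\ge(1-o(1))\pi A^2 .
\]
We have $|a|\le|u(y_1)||v(y_1)|$. Hence, by \eqref{growth},
\[
 \frac2{TA}\int_{y_1}^{y_2}|V_t|^2dy\ge\log|a(\la)|^2-\log|v(\la;y_1)|^2-\log|u(\la;y_2)|^2 .
\]
We estimate the last two terms with Proposition \ref{prop-apriori} and \eqref{W0}. Let $\Omega(J)$ be the harmonic measure at $\la$ of a set
$J\subset\R$, and let $J_s=As+[-BA/2+\ep A,\ BA/2-\ep A]$. Then
\[
 \log|v(\la;y_1)|^2+\log|u(\la;y_2)|^2\le C+\pi A^2\int\Omega(\R\setminus J_s)\,d\varsigma(s).
\]
For $|s|\le1$ we have $\pi\Omega(J_s)=(B-2\ep)/T+O(T^{-3})$, with an implied constant that depends only on $B$. Consequently
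\[
 \int_{-BA}^{BA}|V_t|^2dy\ge\frac{A^3}2\big(B-2\ep-O(T^{-2})-o(1)\big).
\]
Let $t\to\infty$, then $T\to\infty$, and then $\ep\to0$. We find that the mean of $|V_t|^2$ over $[-BA,BA]$ is at least $(1-o(1))A^2/4$.
Together with \eqref{upper} this proves $M_t^2\sim\nu_t/2$ and \eqref{mean}. Finally, $\nu_t\sim\kappa\log t/(2\pi)$ in Case I and
$\nu_t\sim\pi^{-1}\log\log t$ in Case II. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec-thm2}

In Case III we have $\nu_t=0$, so $M_t\le C$ by Proposition \ref{prop-upper}. Every sufficiently large $A$ is therefore admissible for all
$t\ge9$. The form of $r(0\pm)$ was found in Proposition \ref{prop-r}(c). Throughout this section $y$ stays in a fixed compact set.

\subsection{Uniform estimates}

The function $a$ is bounded on $\R$, and by \eqref{zero} and the Phragm\'en--Lindel\"of principle it is bounded in $\C_+$. In particular
$\sup|r|<1$. Since $c<1/2$, \eqref{zero} shows that $u/(\la+i)\in H^2(\C_+)$. The integrand in \eqref{bessel} is at least
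$(1-|R|^2)|F|^2$. So the proof of Proposition \ref{prop-apriori} applies with $W=1$ and $h=0$. For $\la_0=i$ it gives $[p]\le C$ and
$\|F\|_2\le C$.

By \eqref{u-bracket} we then have $|p|\le C$ and $|p_1|-|p_2|\ge1/C$. On $\R$, $|F|\ge(|p_1|-|p_2|)|u_1|/|\la+i|$ and $|u_2|\le|u_1|$. The same
argument applies to $v$, and $|w|\le|v|$. Hence
\begin{equation}\label{H2}
 \|m/(\la+i)\|_{H^2(\C_+)}\le C\qquad\text{uniformly in }t .
\end{equation}

For large $A$ we have $K\subset[-3A,3A]$. By Cauchy's estimates, $\la\tilde g(\la)$ differs from its limit by $O(A^2/|\la|)$ when $|\la|\ge6A$.
Lemma \ref{lem-schur} with $A=\beta^{1/3}$ therefore gives, for large $\beta$,
\begin{equation}\label{unif}
 |V_t(y)-\beta g(i\beta;y)|\le C\beta^{-1/3}\qquad\text{uniformly in }t .
\end{equation}
Since $|g_y|\le\beta+2M_t$, the functions $V_t$ are equicontinuous.

Next we control the diagonal entries of $m$. In the original variable $z$, \eqref{growth} gives $\log|a(i\beta)|\le\|q_0\|_2^2/\beta$.
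Comparison with the Poisson integral shows that $\nu(z)=\pi^{-1}\log|a(z)|$ is integrable on $\R$. It is also bounded, and it tends to $\nu_0$
as $z\to0$. Put
\[
 \delta(\la)=\exp\Big(-i\int_0^\infty\frac{\nu(\alpha/\sqrt t)}{\alpha-\la}\,d\alpha\Big),\qquad \la\in\C_+ .
\]
The functions $\delta^{\pm1}$ are uniformly bounded, and $\delta(i\beta)\to1$ as $\beta\to\infty$. We have $|\delta|=1$ on the negative axis and
$|\delta|=|a|$ on the positive axis. By dominated convergence,
\begin{equation}\label{delta}
 e^{i\varphi(t)}\delta(\la)\to(-\la)^{i\nu_0}\qquad\text{as }t\to\infty .
\end{equation}

Now fix a large $A$. By \eqref{newscat}, $\tilde u/\delta=(\delta\tilde w)^*$ on $\R\setminus[-3A,3A]$. So $\tilde u_1/\delta$ continues to the lower
half-plane as $\overline{(\delta\tilde w_2)(\bar\la)}$. The resulting function is analytic outside $[-3A,3A]$ and tends to $1$ at infinity. By
\eqref{H2} it is $O(|\im\la|^{-1/2})$ on the circle $|\la|=4A$, uniformly in $t$. By Cauchy's formula it is therefore $1+O(1/\la)$, uniformly
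in $t$. Using \eqref{E} and $|f|,|g|\le C/\beta$, we conclude that
\begin{equation}\label{norm}
 m(i\beta)\delta(i\beta)^{-\sigma_3}=I+O(1/\beta)\qquad\text{as }\beta\to\infty,\text{ uniformly in }t .
\end{equation}

\subsection{Convergence to the model RH problem}

The RH problem (a)--(c) has at most one solution. Indeed, let $m_1,m_2$ be solutions and put $Z=m_1m_2^{-1}$. Then $Z/(\la+i)^2\in H^1(\C_+)$,
and (b) gives $Z=\sigma_1\bar Z\sigma_1$ on $\R$. So $Z$ extends by Schwarz reflection to an entire function that is
$O((1+|\la|)^2/|\im\la|)$. It is therefore a polynomial, and (c) gives $Z=I$.

Fix $y$ and let $\hat m_t=e^{i\varphi(t)\sigma_3}m$. By \eqref{H2}, every sequence $t\to\infty$ has a subsequence along which $\hat m_t/(\la+i)$
converges weakly in $H^2(\C_+)$, and hence locally uniformly in $\C_+$. The limit of $\hat m_t$ satisfies (a). It satisfies (b) by \eqref{scat},
because $r(\la/\sqrt t)\to r_\pm$ boundedly and $e^{i\varphi\sigma_3}$ commutes with $*$. It satisfies (c) by \eqref{delta} and \eqref{norm}.
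Thus $m^\infty$ exists, and $\hat m_t\to m^\infty$ as $t\to\infty$.

The ratio of the entries of the second column of $\hat m_t$ is $e^{2i\varphi(t)}g$. So \eqref{unif} shows that the limit \eqref{Vdef} exists
and that $e^{2i\varphi(t)}V_t(y)\to V(y)$. By equicontinuity the convergence is locally uniform. This proves \eqref{selfsim}.

\subsection{The differential equations}

For $\tau>0$ we have $\varphi(t\tau)-\varphi(t)\to\frac12\nu_0\log\tau$. The solutions $e^{2i\varphi(t)}\sqrt t\,q(y\sqrt t,t\tau)$ of the
Schr\"odinger equation therefore converge, pointwise and locally boundedly, to
\[
 \tau^{-1/2-i\nu_0}V(y/\sqrt\tau).
\]
This function solves the equation in the sense of distributions. Hence $V$ satisfies \eqref{ode} and is smooth.

Let $\Psi(y,\la)=m^\infty(\la;y)e^{i\theta\sigma_3/2}$. The corresponding solutions of the Lax pair converge in the same way to
$\tau^{-i\nu_0\sigma_3/2}\Psi(y/\sqrt\tau,\la\sqrt\tau)$. Both equations \eqref{lax} pass to the limit; for the term with $Q_y$ we write
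$Q_y\psi=(Q\psi)_y-QL\psi$. Differentiation at $\tau=1$ gives
\begin{equation}\label{iso}
 \la\Psi_\la=\mathcal A(\la)\Psi,\qquad \mathcal A=2H+yL+i\nu_0\sigma_3 ,
\end{equation}
where $L,H$ are formed with the potential $V$. The matrix $\mathcal A$ is a quadratic polynomial in $\la$, and
\[
 \mathcal A(0)=\begin{pmatrix}i(\nu_0-2|V|^2)&yV+2iV'\\ y\bar V-2i\bar V'&-i(\nu_0-2|V|^2)\end{pmatrix}.
\]

It remains to find the exponents of \eqref{iso} at the origin. Let $\Psi_1,\Psi_2$ be the columns of $\Psi$, so that
$\Psi_2=\Psi_1^*+r_\pm\Psi_1$ on the two half-lines. Put
\begin{align*}
 Y_1&=e^{-i\vartheta/2}(-i\la)^{c}\big(\Psi_2+e^{i\vartheta}(1-\mu)\cos(\pi c)\Psi_1\big),\\
 Y_2&=ie^{-i\vartheta/2}(-i\la)^{-c}\big(\Psi_2-e^{i\vartheta}(1+\mu)\cos(\pi c)\Psi_1\big).
\end{align*}
By \eqref{rpm}, on the two half-lines the brackets equal $\Psi_1^*+e^{i\vartheta\pm i\pi c}\Psi_1$ and $\Psi_1^*-e^{i\vartheta\mp i\pi c}\Psi_1$,
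respectively. It follows that $Y_j^*=Y_j$ on $\R$. Since $c<1/2$, both functions are locally of Hardy class $H^1$, so they extend to entire
functions. Their determinant is a nonzero constant, and therefore $Y_1(0)\ne0$.

Now $(-i\la)^{-c}Y_1$ solves \eqref{iso}, so $\mathcal A(0)Y_1(0)=-cY_1(0)$. As $\mathcal A(0)$ is traceless, $\det\mathcal A(0)=-c^2$. This is
\eqref{first}. It shows in particular that $V\not\equiv0$. Together with \eqref{selfsim} and $M_t\le C$, this proves that $\|q(\cdot,t)\|_\infty$ is
of exact order $t^{-1/2}$. \qed

\section{Odd initial data}\label{sec-odd}

\begin{proof}[Proof of Corollary \ref{cor}]
If $q_0$ is odd, then $v(x,z)=u(-x,-\bar z)^*$. At $x=0$ this gives $g(z)=\overline{f(-\bar z)}$. Hence $g_0=\bar f_0$ and $D_-=D_+$ in Lemma
\ref{lem-low}. So $q_0$ is resonant, and $\kappa=2c-\min(2c,1)$.

If $c<1/2$, Proposition \ref{prop-r}(c) gives $\mu=0$, and thus $\nu_0=-\pi^{-1}\log\cos\pi c$. The solution is odd for all $t$, so $V(0)=0$.
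Then \eqref{first} at $y=0$ reads $4|V'(0)|^2=c^2+\nu_0^2$.
\end{proof}

\end{document}
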